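\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cy}[1]{\Z/#1\Z}
\newcommand{\dm}[1]{\langle #1\rangle}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Torsion Subgroups in Cyclotomic Towers]{Torsion Subgroups of Elliptic Curves over the Cyclotomic $\Z_2$- and $\Z_3$-Extensions of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the cyclotomic $\Z_p$-extension of $\Q$, where $p=2$ or $3$. We classify the torsion subgroups of all elliptic curves defined over $F$. Exactly eighteen groups occur for each of the two fields.
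\end{abstract}

\maketitle

\section{Introduction}

To classify the torsion subgroups of elliptic curves over a field $K$, one has to decide, for all $N$ at once, whether the modular curve $X_1(N)$ has a non-cuspidal point over $K$. In this paper we solve this problem for two fields of infinite degree over $\Q$.

We begin with what is known over number fields. By Mazur's theorem \cite{Mazur77}, the torsion subgroups over $\Q$ are the fifteen groups
\[
\cy{N}\quad(1\le N\le 10,\ N=12),\qquad \cy2\oplus\cy{2N}\quad(1\le N\le4).
\]
The list for quadratic fields is due to Kamienny \cite{Kamienny} and Kenku and Momose \cite{KM}, and Najman \cite{Najman10} treated the fields $\Q(i)$ and $\Q(\sqrt{-3})$ individually. Complete lists are now known up to degree $6$; see \cite{Najman26} and its references. Merel \cite{Merel96} bounded the torsion in every degree (see also \cite{Yap}), but such a bound must grow with the degree.

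There are also classifications over infinite extensions. Laska and Lorenz \cite{LL} and Fujita \cite{Fujita} studied curves over $\Q$ in the maximal elementary abelian $2$-extension, and Ejder \cite{Ejder} did the same over the quadratic cyclotomic fields. Chou \cite{Chou} treated curves over $\Q$ in $\Q^{\mathrm{ab}}$, and Chou, Daniels, Krijan and Najman \cite{CDKN} treated them in the $\Z_p$-extensions of $\Q$. In all these results the curve is defined over a fixed number field and only its points lie in the infinite extension. The torsion is then controlled by the isogenies over the base field.

Here we allow the curve itself to be defined anywhere in the tower. Let $p=2$ or $3$ and let
\[
F=\Q\bigl(\cos(2\pi/p^n):n\ge1\bigr)
\]
be the cyclotomic $\Z_p$-extension of $\Q$. We prove (see Theorem \ref{main}) that, as $E$ runs over all elliptic curves over $F$, the groups $E(F)_{\tors}$ are exactly Mazur's fifteen groups together with
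\begin{enumerate}
\item $\cy{11}$, $\cy{16}$ and $\cy2\oplus\cy{10}$ if $p=2$;
\item $\cy{21}$, $\cy{27}$ and $\cy2\oplus\cy{10}$ if $p=3$.
\end{enumerate}
Thus a single short list serves for all the layers, whose degrees are unbounded. The groups $\cy{11}$, $\cy{16}$ and $\cy2\oplus\cy{10}$ do not come from curves over $\Q$.

For fixed $N$ of genus at least $2$, the theorems of Kato \cite{Kato}, Rohrlich \cite{Rohrlich}, Ribet and Faltings show that $X_1(N)(F)$ is finite, but they do not determine it. Thorne \cite{Thorne} determined the points on two curves of level $15$. To treat all levels, we move a point down the tower one layer at a time. Each step is a variant of Mazur's formal immersion argument \cite{Mazur78} at the wildly ramified prime, and needs only one non-zero twisted $L$-value. That value comes from a closed path of at most eight Manin symbols, however high the layer is. Kato's theorem was combined with formal immersions over $\Q(\mu_N)$ by Merel \cite{Merel01}. Our way of detecting non-zero paths is in the spirit of \cite{Merel96} and of Parent \cite{Parent}.

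After the preliminaries of \S\ref{background} and \S\ref{tower}, we construct these paths in \S\ref{symbols}. In \S\ref{curves} we prove the descent statement, Proposition \ref{descent}, and find the points on some curves of small level. The main result of \S\ref{oddsection} is Proposition \ref{odd}, which in particular disposes of all large primes. The remaining groups are excluded in \S\ref{restrictions}, and the classification is completed in \S\ref{mainsection}.

\section{Background}\label{background}

Throughout, $p$ is $2$ or $3$, and $q\ge8$ is a power of $p$. We write $F_m=\Q(\zeta_m+\zeta_m^{-1})$, so $F_3=F_4=\Q$. The group $G_q=\Gal(F_q/\Q)=(\cy q)^\times/\{\pm1\}$ is a cyclic $p$-group. Its element $\tau=1+q/p$ has order $p$ and fixed field $F_{q/p}$. We call a character $\chi$ of $G_q$ \emph{new} if $\chi(\tau)\ne1$. The new characters are the even primitive characters modulo $q$, and they are all conjugate over $\Q$.

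For $N\ge5$, the non-cuspidal points of $X_1(N)$ over a field of characteristic zero correspond to the pairs $(E,P)$ over that field, with $P$ of order $N$. Passing to $E/\dm P$, we may equally view them as elliptic curves with an embedding of $\mu_N$, and we use this second description for the complex uniformization. It gives a smooth model over $\Z$ in which the cusp $\infty$ is a section. The Tate curve $(\Gm/t^{\Z},\mu_N)$ identifies the completion along $\infty$ with $\operatorname{Spf}\Z[[t]]$; see \cite[\S\S9.3, 12.3]{DI}.

All modular forms have weight two. For $f=\sum a_kt^k$ we put $L(f,\chi,s)=\sum a_k\chi(k)k^{-s}$. If $f$ is a newform of level dividing $N$, then $A_f$ is the associated quotient of $J_1(N)$. The coefficient field $K_f$ acts on $A_f$ up to isogeny, and its eigendifferentials pull back to the forms $f'\,dt/t$, where $f'$ runs over the conjugates of $f$. By \cite{Shimura}, the vanishing of $L(f,\chi,1)$ is unchanged when $f$ and $\chi$ are conjugated simultaneously.

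\begin{theorem}[{\cite[Corollary 14.3]{Kato}}]\label{kato}
If $g$ is a newform and $L(g,1)\ne0$, then $A_g(\Q)$ is finite.
\end{theorem}

\begin{lemma}\label{twist}
Let $f$ be a newform.
\begin{enumerate}
\item If $L(f,\chi,1)\ne0$ for some new $\chi$, then there are an embedding $\iota:K_f\to\bar\Q$ and a new character $\chi'$ such that the $(\iota,\chi')$-eigenspace of $K_f[G_q]$ in $A_f(F_q)\otimes\bar\Q$ is zero.
\item If $L(f,\chi,1)\ne0$ for every new $\chi$, then $(\tau-1)A_f(F_q)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=(\tau-1)\operatorname{Res}_{F_q/\Q}A_f$. Then $B(\Q)\otimes\Q=(\tau-1)A_f(F_q)\otimes\Q$. The algebra $K_f\otimes\Q(\chi)$ acts on $B$ up to isogeny, and its field factors cut $B$ into isogeny factors $B_j$. By comparison of Tate modules and Faltings's isogeny theorem, each $B_j$ is isogenous to a power of $A_{f\otimes\chi}$ for some new $\chi$, and every new $\chi$ occurs. The series $L(f,\chi,s)$ is the $L$-series of the newform $f\otimes\chi$ with the Euler factor at $p$ removed. By Theorem \ref{kato}, some $B_j(\Q)$ is finite in case (1), and all of them are finite in case (2).
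\end{proof}

We will use the following case of local-global compatibility twice.

\begin{theorem}[\cite{Carayol}]\label{local}
Let $f$ be a newform whose level and whose character $\psi$ have conductors exactly divisible by the same power $p^e>1$. For $\ell\ne p$, the $\ell$-adic representation of $f$ on a decomposition group at $p$ is a sum of two characters. One is unramified with Frobenius eigenvalue $a_p$, where $|a_p|^2=p$, and inertia acts on the other through $\psi$.
\end{theorem}

We also need what is known for curves defined over $\Q$.

\begin{theorem}[{\cite[Theorems 1.2, 1.3 and \S5]{CDKN}}]\label{cdkn}
Each of Mazur's fifteen groups is $E(F)_{\tors}$ for some $E/\Q$, and for $p=3$ so are $\cy{21}$ and $\cy{27}$. Moreover, $X_1(18)(F_9)$ consists of cusps.
\end{theorem}

Equations, Mordell--Weil groups over $\Q$, isogenies and Hecke eigenvalues in small level are taken from \cite{Cremona,LMFDB}. All the new computations below can be done by hand.

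\section{The Cyclotomic $\Z_p$-Extensions}\label{tower}

The prime $p$ is totally ramified in $F$. We write $L_q$ for the completion of $F_q$ above $p$, so that $G_q=\Gal(L_q/\Q_p)$, and we normalize the valuation by $v(p)=1$. Since $F$ is real, every finite subgroup of $E(F)$ has the form $\cy N$ or $\cy2\oplus\cy{2N}$. We record three local facts. Congruences like the first were used for heights in \cite{AD}.

\begin{lemma}\label{close}
For every integral $y\in L_q$ we have $v(\tau y-y)>1/(p-1)$.
\end{lemma}

\begin{proof}
The ring of integers is $\Z_p[\zeta+\zeta^{-1}]$, where $\zeta=\zeta_q$. With $\omega=\zeta^{q/p}$ we have
\[
(\tau-1)(\zeta+\zeta^{-1})=(\omega-1)(\zeta-\omega^{-1}\zeta^{-1}).
\]
The first factor has valuation $1/(p-1)$ and the second has positive valuation.
\end{proof}

\begin{lemma}\label{good}
Let $A/F_{q/p}$ be an abelian variety with good reduction above $p$, and let $Q\in A(F_q)$. If $Q^\tau-Q$ is torsion, then $Q^\tau=Q$.
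\end{lemma}

\begin{proof}
By Lemma \ref{close}, $Q^\tau-Q$ is a point of the formal group whose coordinates have valuation greater than $1/(p-1)$. The logarithm is injective on such points.
\end{proof}

We say that $(E,P)$ is of \emph{Tate type} if $E$ has split multiplicative reduction above $p$ and $\dm P$ injects into the group of components.

\begin{lemma}\label{reduction}
Let $P\in E(F)$ have order $N>2p+1$, with $N$ prime to $2p$. Then $(E,P)$ is of Tate type.
\end{lemma}

\begin{proof}
Work over a layer where $E$ and $P$ are defined. The residue field is $\mathbb F_p$, and $\dm P$ injects into the special fiber of the N\'eron model. Good reduction would give $N\le2p+1$, additive reduction $N\le4$, and non-split multiplicative reduction $N\mid2(p+1)$. Hence the reduction is split multiplicative. The identity component has $p-1\le2$ points, so it meets $\dm P$ trivially.
\end{proof}

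\section{Modular Symbols}\label{symbols}

Let $X$ be $X_1(N)$ or $X_0(N)$. Let $\M$ be the largest torsion-free quotient of $H_1(X,\text{cusps};\Z)$ on which $z\mapsto-\bar z$ acts trivially, and let $\{\alpha,\beta\}\in\M$ be the class of the path from $\alpha$ to $\beta$. Cusp forms pair with $\M$ by
\[
\langle\{\alpha,\beta\},f\rangle=\int_\alpha^\beta f\,dz+\int_{-\alpha}^{-\beta}f\,dz.
\]
Let $H\subset\M$ be the saturation of the image of $H_1(X,\Z)$. Then $H\otimes\Co$ is dual to the space of cusp forms. For $a\in G_q$ put
\[
\theta(a)=\Bigl\{\frac aq,\ \frac aq+\frac ap\Bigr\},\qquad\theta_f(a)=\langle\theta(a),f\rangle,
\]
and let $\Theta_q\subset\M$ be generated by the $\theta(a)$. It contains $\{a/q,a/q+j/p\}$ whenever $p\nmid a$. For fixed $q$, the cusp $a/q$ depends only on $a$ modulo $\gcd(q,N)$. Hence $\Theta_q\subset H$ if $q\nmid N$. This also holds for $X_0(24)$ and $q=8$, as that curve has only one cusp of denominator $8$.

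\begin{lemma}\label{birch}
The characters which occur in the Fourier expansion of $\theta_f$ on $G_q$ are exactly the new characters $\chi$ with $L(f,\chi,1)\ne0$.
\end{lemma}

\begin{proof}
Put $\lambda(a)=\langle\{\infty,a/q\},f\rangle$. Then $\theta_f(a)=\lambda(\tau a)-\lambda(a)$, so
\[
\sum_a\bar\chi(a)\theta_f(a)=(\chi(\tau)-1)\sum_a\bar\chi(a)\lambda(a).
\]
For primitive $\chi$, the last sum is a non-zero constant times $L(f,\chi,1)$, by Birch's formula \cite{Manin}.
\end{proof}

The next lemma is a form of the usual norm relation \cite{MSD}. When $p\mid N$, we write $T_p$ for $U_p$.

\begin{lemma}\label{climb}
Suppose that $T_p$ is invertible on $H/pH$ and that $\Theta_q\subset H$. If $\Theta_q\not\subset p\M$, then $\Theta_{pq}\not\subset p\M$.
\end{lemma}

\begin{proof}
Let $x=a/q$ with $p\nmid a$. Since $\{px,px+1\}=0$, we have
\[
T_p\Bigl\{x,x+\frac1p\Bigr\}=\sum_{j=0}^{p-1}\Bigl\{\frac{x+j}p,\frac{x+j}p+\frac1{p^2}\Bigr\}\equiv p\Bigl\{\frac xp,\frac xp+\frac1{p^2}\Bigr\}\pmod{\Theta_{pq}}.
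\]
If $\Theta_{pq}\subset p\M$, then $T_p\Theta_q\subset H\cap p\M=pH$, and so $\Theta_q\subset pH$.
\end{proof}

\subsection{Short cycles}
Now let $X=X_1(N)$. A \emph{vertex} is an element of $\cy N$ taken up to sign. If $ad-bc=\pm1$, then $\{a/c,b/d\}$ depends only on the vertices $c$ and $d$, and we denote it by $[c,d]$. By Manin's presentation \cite{Manin}, $\M$ is the torsion-free quotient of the group with generators $[c,d]$, where $\gcd(c,d,N)=1$, and relations
\begin{equation}\label{manin}
[c,c]=0,\qquad[c,d]=-[d,c],\qquad[c,d]+[d,c\pm d]+[c\pm d,c]=0.
\end{equation}
We call $[c,d]$ an \emph{edge} if $c\ne d$. It lies on the \emph{triangles} $\{c,d,c+d\}$ and $\{c,d,c-d\}$. A triangle with a repeated vertex is \emph{degenerate} and gives no new relation. We write
\[
(c_1,\dots,c_k)=[c_1,c_2]+\dots+[c_{k-1},c_k]+[c_k,c_1].
\]
Multiplication of all vertices by a unit $a$ is an automorphism $\dm a$ of $\M$.

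\begin{lemma}\label{cycles}
The following elements lie in $\Theta_q$.
\begin{align*}
z_\pm&=(q,1,p,s\pm1),&&s=q/p;\\
y&=(q,u-1,4,u+1),&&u=q/4,\ \text{ if }16\mid q;\\
w_\pm&=(1,3,8,u\pm3,3u\pm1,q,u\mp1,8),&&u=q/8,\ \text{ if }64\mid q;\\
w_\pm&=(1,2,9,u\pm2,4u\mp1,q,u\mp1,9),&&u=q/9,\ \text{ if }81\mid q.
\end{align*}
For $p=2$ we have $z_\pm=\theta(1)$ and $y=\theta(1+q/4)$.
\end{lemma}

\begin{proof}
Let $h^2\mid q$, let $u=q/h$, and suppose $b'h-bh'=1$. The map $x\mapsto(bx+b')/(hx+h')$ preserves Farey neighbors. It sends $\infty$ to $b/h$ and $(u-h')/h$ to $b/h+1/q$, and it sends $u/h-r/m$ to a fraction with denominator $mu+mh'-rh$. As $u/h$ is an integer, a Farey path of fractions $r/m$ from $\infty$ to $h'/h$ gives one from $b/h$ to $b/h+1/q$. Adding a path from $0$ to $b/h$, we get the following paths from $0$ to $b/h+1/q$.
\[
\begin{array}{c|l|l}
b/h&r/m&\text{denominators along the path}\\ \hline
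0&&1,\ q\\
\pm1/h&0,\ \mp1/h&1,\ h,\ u\mp1,\ q\\
\pm3/8&0,\ \mp1/3,\ \mp3/8&1,\ 3,\ 8,\ u\mp3,\ 3u\mp1,\ q\\
\pm4/9&0,\ \pm1/4,\ \pm2/9&1,\ 2,\ 9,\ u\pm2,\ 4u\mp1,\ q
\end{array}
\]
The four elements are the differences of the paths for the pairs $(\mp\frac1p,0)$, $(-\frac14,\frac14)$, $(\mp\frac38,\pm\frac18)$ and $(\pm\frac49,\pm\frac19)$.
\end{proof}

These cycles depend only on $s$ or $u$ modulo $N$, and changing the sign of this residue permutes them up to sign. The following criterion shows that they are usually non-zero.

\begin{lemma}\label{fan}
Let $z$ be an integral combination of edges with endpoints in a set $V$, and suppose that some unit lies outside $V$. Suppose that an edge $[c,d]$ has coefficient $\pm1$ in $z$, and that each of the two vertices $w=c\pm d$ satisfies one of the following:
\begin{enumerate}
\item $w=c$ or $w=d$;
\item $w\notin V$ and $\gcd(w,N)\le4$.
\end{enumerate}
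Then $z\notin p\M$. In particular $z\ne0$.
\end{lemma}

\begin{proof}
If $z\in p\M$, then $z\otimes\frac1p=0$ in $\M\otimes\Q/\Z$. Tensoring with $\Q/\Z$ kills torsion, so $z/p$ is a formal sum $\sum\mu(T)\,\partial T$ of boundaries of triangles, with $\mu(T)\in\Q/\Z$. We set $\mu=0$ on degenerate triangles.

Let $w\notin V$. No edge at $w$ occurs in $z$. So if $\mu$ vanishes on one of the two triangles on such an edge, it vanishes on the other. If $w$ is a unit, the triangles at $w$ are $\{w,kw,(k+1)w\}$, and consecutive ones share an edge at $w$. Starting from the degenerate triangle with $k=1$, we see that $\mu$ vanishes on all of them.

Suppose instead that $1<\gcd(w,N)\le4$, and choose a unit $a\notin V$. Every neighbor of $w$ is congruent to $\pm a$ modulo $\gcd(w,N)$. Hence the triangles at $w$ are $\{w,a+kw,a+(k+1)w\}$. The one with $k=0$ contains $a$, so again $\mu$ vanishes on all of them.

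Thus $\mu$ vanishes on both triangles on $[c,d]$. But this edge has coefficient $\pm1/p$ in $z/p$, a contradiction.
\end{proof}

\subsection{Three homomorphisms}
In levels $20$, $21$ and $24$ we have to work with one particular newform. For $N=20$ let $\psi$ be the even character with $\psi(3)=i$, and for $N=21,24$ let $\psi$ be trivial.

\begin{lemma}\label{phi}
For $N=20,21,24$ there is a homomorphism $\phi:\M\to\Z[i]$ with $\phi\circ\dm a=\psi(a)\phi$ and with the following values $\phi[1,k]$.
\[
\begin{array}{c|ccccccccccccc}
k&0&1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
N=20&0&0&1&1&0&0&0&i&i&2i&i\\
N=21&0&0&1&0&0&0&0&0&0&-1&-1\\
N=24&0&0&0&0&0&0&0&0&0&1&1&0&0
\end{array}
\]
It vanishes on the edges with no unit endpoint, except that $\phi[8,3]=\phi[8,9]=1$ for $N=24$.
\end{lemma}

\begin{proof}
Since $N$ has only two prime factors, every triangle has a unit vertex. So the relations \eqref{manin} reduce to $\phi[1,k]=-\psi(k)\phi[1,k^{-1}]$ for units $k$, and to $\phi[k,k+1]=\phi[1,k+1]-\phi[1,k]$ for $2\le k<N/2$. Both are checked directly from the table.
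\end{proof}

For $N=21,24$ the map $\phi$ factors through the group $\M$ of $X_0(N)$. For $N=20$ the cusp forms with character $\psi$ or $\bar\psi$ are spanned by two conjugate newforms with coefficient field $\Q(i)$. The restriction of $\phi$ to $H$ is therefore a multiple of the pairing with one of them.

\section{Rational Points on Modular Curves}\label{curves}

\begin{prop}\label{descent}
Let $N\ge5$, and suppose that $0\ne\Theta_q\subset H$ on $X_1(N)$ for every $q$. Then every pair $(E,P)$ over $F$ of Tate type, with $P$ of order $N$, is defined over $\Q$.
\end{prop}

\begin{proof}
Let $x\in X_1(N)(F)$ be the corresponding point, and suppose that its field of definition is $F_q\ne\Q$. Replacing $P$ by another generator of $\dm P$, we may assume that locally $E=\Gm/t^{N\Z}$ and $P=t$, with $v(t)>0$. Then $E/\dm P=\Gm/t^\Z$, and $x$ is the point with parameter $t$ at the cusp $\infty$. The $j$-invariant of this quotient lies in $F_q$, so $t\in L_q$. The conjugate $x^\sigma$ has parameter $\sigma t$. In particular $\delta=\tau t-t$ is not zero.

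Some form $f(dz)$, with $f$ a newform of level dividing $N/d$, is non-zero on $\Theta_q$. Its twisted $L$-values are $\chi(d)d^{-1}L(f,\chi,1)$. By Lemma \ref{birch}, we may apply Lemma \ref{twist}(1) to $f$. Fix an embedding $\bar\Q\to\Co_p$. After replacing $f=\sum a_kt^k$ by a conjugate, we obtain a new character $\chi$ such that
\[
\sum_{\sigma\in G_q}\bar\chi(\sigma)\log_f(Q^\sigma)=0\qquad\text{for all }Q\in A_f(F_q).
\]
Here $\log_f$ is the $p$-adic logarithm attached to the differential $f\,dt/t$; the sum vanishes because it factors through the zero eigenspace.

By the N\'eron property, the formal neighborhood of $\infty$ maps to the formal group of $A_f$. Hence $\log_f(x^\sigma-\infty)=\sum a_k\sigma(t)^k/k$. Put
\[
R(y)=\sum_{\sigma\in G_q}\bar\chi(\sigma)\sigma(y),\qquad\delta_k=\frac{(\tau t)^k-t^k}k.
\]
Taking for $Q$ the image of $x^\tau-x$, we find
\begin{equation}\label{logs}
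\sum_{k\ge1}a_kR(\delta_k)=0.
\end{equation}
We will show that the first term is strictly larger than all the others.

By Lemma \ref{close} we have $v(\delta)>1/(p-1)$, while $v(j)\le(j-1)/(p-1)$ for all $j\ge1$. The identity
\[
\delta_k=\sum_{j=1}^k\binom{k-1}{j-1}t^{k-j}\frac{\delta^j}j
\]
therefore gives $v(\delta_k)>v(\delta)$ for $k\ge2$.

By the normal basis theorem, $(\tau-1)L_q$ has dimension one over the field
\[
K=\Q_p[G_q]/(1+\tau+\dots+\tau^{p-1}),
\]
which $\chi$ identifies with $\Q_p(\chi)$. So $\delta_k=\lambda_k\delta$ for some $\lambda_k\in K$. The ring of integers of $K$ is the image of $\Z_p[G_q]$, whose action never lowers valuations. If $k\ge2$ and $\lambda_k$ were outside the maximal ideal, then $\delta=\lambda_k^{-1}\delta_k$ would give $v(\delta)\ge v(\delta_k)$. Hence $v(\chi(\lambda_k))>0$ for $k\ge2$.

Finally, $R(\sigma y)=\chi(\sigma)R(y)$. The map $R$ is non-zero on $L_q$ by the linear independence of field automorphisms. As $\chi(\tau)\ne1$, it is non-zero on $(\tau-1)L_q=K\delta$, and so $R(\delta)\ne0$. Now \eqref{logs} reads
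\[
R(\delta)\Bigl(1+\sum_{k\ge2}a_k\chi(\lambda_k)\Bigr)=0.
\]
This is impossible, since the $a_k$ are algebraic integers.
\end{proof}

In small levels a point need not be of Tate type, so we use Lemma \ref{twist}(2) instead. If $K_f$ is linearly disjoint from $\Q(\chi)$, all new characters are conjugate over $K_f$. In that case, by Lemma \ref{birch}, the hypothesis of Lemma \ref{twist}(2) holds as soon as $\theta_f\ne0$.

\subsection{The modular curves $X_1(14)$, $X_1(15)$, $X_1(16)$ and $X_1(18)$}

\begin{prop}\label{small}
Let $p=3$ and $N=14,15,16$ or $18$. Then $X_1(N)(F)$ consists of cusps.
\end{prop}

\begin{proof}
In each case $J_1(N)=A_f$ for a newform $f$. First let $N=14,15,16$. Then $K_f\subset\Q(i)$, and $a_3$ is $-2$, $-1$, $-1\pm i$ respectively, so $T_3$ is invertible on $H/3H$. For $q=9$ we have $z_-=(9,1,3,2)=(9,1,2)$. Lemma \ref{fan}, applied to the edge $[1,2]$, shows that $z_-\notin3\M$. By Lemma \ref{climb}, $\Theta_q\ne0$ for all $q$. Hence $(\tau-1)J_1(N)(F_q)$ is always finite.

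For $N=14,16$, Lemma \ref{good} now gives $X_1(N)(F)=X_1(N)(\Q)$. The elliptic curve $X=X_1(15)$ has rank zero over $\Q$, so $X(F)$ is torsion. As $F$ is real, a point of odd prime order would generate a Galois stable subgroup, but $X$ has no rational isogeny of odd prime degree. Since $X$ has a rational point of order $2$, its $2$-power torsion generates a pro-$2$ extension of $\Q$. Therefore $X(F)=X(\Q)$ here too. By Mazur's theorem, all these rational points are cusps.

Now let $N=18$ and $q\ge27$. Then $K_f=\Q(\sqrt{-3})$, and the character $\psi$ of $f$ is cubic of conductor $9$. We have $z_-=(9,1,3,8)$, which is non-zero by Lemma \ref{fan} with the edge $[1,3]$. So we may assume that $L(f,\chi,1)\ne0$ for some new $\chi$. Since $\bar f=f\otimes\bar\psi$, complex conjugation gives $L(f,\bar\psi\bar\chi,1)\ne0$. The new characters form two orbits over $K_f$, distinguished by their value at $\tau$. As $\psi(\tau)=1$, the characters $\chi$ and $\bar\psi\bar\chi$ represent both orbits, and Lemma \ref{twist}(2) applies. By Theorem \ref{local}, $J_1(18)$ has good reduction above $3$ over $F_9$. Lemma \ref{good} gives $X_1(18)(F)=X_1(18)(F_9)$, and we conclude by Theorem \ref{cdkn}.
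\end{proof}

\subsection{The modular curve $X_1(20)$}

\begin{prop}\label{20}
For $p=2$ and for $p=3$, the set $X_1(20)(F)$ consists of cusps.
\end{prop}

\begin{proof}
Let $f$ be the newform attached to $\phi$ after Lemma \ref{phi}. The subvariety $A=(1-\dm9)J_1(20)$ is isogenous to $A_f$. We first show that $L(f,\chi,1)\ne0$ for all $q$ and all new $\chi$.

Let $p=3$. It is enough to find an element of $\Theta_q$ on which $\phi$ is non-zero. The table lists one of $z_\pm$ in the first three rows and one of $\dm3w_\pm$ in the last.
\[
\begin{array}{c|l|c}
\pm q\bmod20&\text{cycle}&\phi\\ \hline
9&(9,1,3,2)&2-2i\\
7&(7,1,3,8)&1-i\\
1&(1,1,3,8)&1-i\\
3&(3,6,7,7,1,9,2,7)&1+3i
\end{array}
\]

Let $p=2$. For $q=8$ there is one new character, and $\phi(z_-)=\phi(8,1,2,3)=1-i$. For $q\ge16$ put $\rho=1+q/4$, so that $\rho^2=\tau$. The new characters form two orbits over $\Q(i)$, according as $\chi(\rho)=i$ or $-i$. If the $L$-values vanished on one orbit, Lemma \ref{birch} would give $\theta_f(\rho)=\pm i\,\theta_f(1)$, that is, $\phi(y)=\pm i\,\phi(z_\pm)$. This is contradicted by the following values.
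\[
\begin{array}{c|l|c|l|c}
\pm q\bmod20&z_\pm&\phi&\pm y&\phi\\ \hline
4&(4,1,2,7)&2&(4,3,4,5)&0\\
8&(8,1,2,3)&1-i&(8,7,4,9)&1-i
\end{array}
\]

Thus $Q^\tau-Q$ is torsion for every $Q\in A(F_q)$. We claim that it is zero. For $p=3$ this is Lemma \ref{good}. Let $p=2$. The character $\psi$ has conductor $20$, so by Theorem \ref{local} the variety $A$ has good reduction over $\Q_2(i)$. The reduction has $2$-rank zero, because $a_2\in\Z[i]$ has norm $2$. Extend $\tau$ to $\mathcal O=\Z_2[\zeta_q]$ by $\zeta_q\mapsto-\zeta_q$. It fixes $i$ and is trivial modulo $2$. Hence $Q^\tau-Q$ lies in the pro-$2$ group $\hat A(2\mathcal O)$.

It remains to see that this group has no point of order $2$. Suppose that the point with coordinate vector $2Y$ is killed by $2$. Then $Y+S(Y)+2S'(Y)=0$, where $S$ is the quadratic part of the series $[2]$, and $S'$ is an integral series of order at least $3$. Modulo the maximal ideal, $S$ is the $2$-operation on the Lie algebra, which is nilpotent since the $2$-rank is zero. So $Y$ reduces to zero, and the equation then forces $Y=0$. This proves the claim.

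Now let $x\in X_1(20)(F_q)$ be non-cuspidal, and take $Q=x-\dm9x$. Then $x+\dm9x^\tau$ and $x^\tau+\dm9x$ are linearly equivalent. The curve has genus $3$ and is not hyperelliptic \cite{IM}, so these divisors are equal. No automorphism of an elliptic curve multiplies a point of order $20$ by $9$, so $x\ne\dm9x$. Hence $x=x^\tau$. By induction $x$ is rational, which contradicts Mazur's theorem.
\end{proof}

\subsection{The modular curves $X_0(21)$, $X_0(24)$, $X_0(27)$ and $X_0(32)$}

\begin{prop}\label{X0}
Let $p=2$ and $N=24,32$, or let $p=3$ and $N=21,24,27$. Then $X_0(N)(F)=X_0(N)(\Q)$.
\end{prop}

\begin{proof}
Each $X=X_0(N)$ is an elliptic curve of rank zero over $\Q$. Let $f$ be its newform. We first show that $\theta_f\ne0$ for every $q$.

For $p=3$ and $N=21,24$ we have $a_3=\pm1$, and $\phi(9,1,2)$ equals $2$ and $-1$ respectively. So Lemma \ref{climb} applies, starting from $q=9$. For $p=2$ and $N=24$, the element $\theta(1)$ is $(8,1,2,3)$ if $q=8$ and $(8,1,2,7)$ otherwise. In both cases $\phi(\theta(1))=-1$.

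Let $N=27$ or $32$, and put $m=3$ or $4$ accordingly. The form $f$ is $\eta(3z)^2\eta(9z)^2$ or $\eta(4z)^2\eta(8z)^2$, so $a_k=0$ unless $k\equiv1\pmod m$. The function $\Lambda(x)=2\pi i\int_\infty^xf\,dz$ therefore satisfies
\[
\Lambda(x+1/m)=\zeta_m\Lambda(x),\qquad\Lambda(-x)=\overline{\Lambda(x)}.
\]
Suppose that $\theta_f=0$. Then $\operatorname{Re}\bigl((\zeta_p-1)\Lambda(a/q)\bigr)=0$ for all $a$ prime to $p$. Applying this to $a$ and to $a+q/m$, we get $\Lambda(a/q)=0$. Since $\Lambda$ uniformizes $X$, each path from $\infty$ to $a/q$ is closed and homologous to zero. So $N\mid q$, and the matrices in $\Gamma_0(N)$ with first column $(a,q)$ are trivial in $H_1(X,\Z)$. On the other hand, the upper left entry defines a homomorphism
\[
\Gamma_0(N)\longrightarrow(\Z/(N/m)\Z)^\times/\{\pm1\}.
\]
It kills the parabolic elements, for which $(a\pm1)^2\equiv0\pmod N$, and there are no elliptic elements. So it factors through $H_1(X,\Z)$. Taking $a=2$ for $N=27$ and $a=3$ for $N=32$ gives a contradiction.

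By Lemma \ref{twist}(2), $X(F)$ is torsion in every case. For $N\ne27$, the curve has a rational point of order $2$ and no rational isogeny of odd prime degree. As for $X_1(15)$, it follows that $X(F)$ is a $2$-group, and that $X(F)=X(\Q)$ if $p=3$. Three cases remain.
\begin{enumerate}
\item Let $p=2$ and $N=24$. The curve is $y^2=(x-1)(x-2)(x+2)$. If its torsion grew, a rational point outside $2X(\Q)$ would lie in $2X(F)$, and then $x-1$, $x-2$ and $x+2$ would be squares in $F$. These points have $x=-2,0,1$ or $4$. In the first three cases $x-2<0$, and in the last $x-1=3$ is not a square in $F$.
\item Let $N=32$. The real locus of $y^2=x^3+4x$ is connected, and $X(\Q)\simeq\cy4$. Any growth would give a Galois stable cyclic subgroup of order $8$. The curve has no such subgroup.
\item Let $N=27$. The real locus is connected, $X(\Q)\simeq\cy3$, and every rational isogeny of prime degree has degree $3$. Any growth would give a Galois stable cyclic subgroup of order $9$, and hence a rational point of order $3$ on $X/X(\Q)$. This quotient is $y^2+y=x^3-270x-1708$, which has trivial rational torsion.\qedhere
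\end{enumerate}
\end{proof}

\section{Odd Torsion}\label{oddsection}

\begin{prop}\label{odd}
Let $E$ be an elliptic curve over $F$, and let $P\in E(F)$ have order $N$ prime to $2p$. Then $N\le11$ if $p=2$, and $N\le7$ if $p=3$.
\end{prop}

\begin{proof}
Suppose not. Replacing $P$ by a multiple, we may assume that
\begin{enumerate}
\item $p=2$, and $N$ is a prime $\ge13$ or one of $15,21,25,27,33,35,49,55,77,121$; or
\item $p=3$, and $N$ is a prime $\ge11$ or one of $25,35,49$.
\end{enumerate}
By Lemma \ref{reduction}, Proposition \ref{descent} and Mazur's theorem, it is enough to show that $\Theta_q\ne0$ on $X_1(N)$ for every $q$. We apply Lemma \ref{fan} to the cycles of Lemma \ref{cycles}. Only the residue of $\pm q$ modulo $N$ matters. Recall that $s=q/p$.

(1) Suppose first that $q\not\equiv\pm1,\pm2,\pm3,\pm4\pmod N$. If both $s+1$ and $s-1$ were congruent to elements of $\{\pm1,\pm3\}$, then $s\equiv0$ or $\pm2$, since $N>8$. This is excluded, so we may choose a sign for which the vertex $s\pm1$ is neither $1$ nor $3$. Then the edge $[1,2]$ occurs exactly once in $z_\pm=(q,1,2,s\pm1)$. Neither $3$ nor the unit $s$ is a vertex of this cycle, and Lemma \ref{fan} gives $z_\pm\ne0$.

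The other residues are covered by the following table, in which the cycles have been shortened using \eqref{manin}. Note that $q\equiv\pm2$ forces $q\ge16$, and $q\equiv\pm4$ forces $q\ge64$.
\[
\begin{array}{c|l|l|c|l}
\pm q&N&\text{cycle}&[c,d]&c\mp d\\ \hline
1&\text{all}&\dm2z_-=(2,4,1)&[1,2]&1,\ 3\\
2&\text{all}&\dm2y=(4,1,8,3)=(1,8,3)&[3,1]&2,\ 4\\
3&\text{all}&\dm2z_+=(6,2,4,5)=(6,4,5)&[4,5]&1,\ 9\\
4&\ne13,15,19,29&\dm2w_+=(2,6,16,7,5,8,1,16)&[5,8]&3,\ 13\\
4&13,\ 15&\dm2w_+=(2,6,1)&[1,2]&1,\ 3\\
4&19,\ 29&\dm2w_-=(2,6,16,5,1,8,3,16)&[1,8]&7,\ 9
\end{array}
\]
In each row the edge occurs once, and each vertex in the last column is either an endpoint of the edge or not on the cycle. This is clear for $N>32$, when distinct entries are distinct vertices, and is checked directly for the smaller $N$. In the third row $3\nmid N$. So the only non-unit in the last column is $3$, when $3\mid N$. In that case a unit off the cycle is $8$ in the first row, and $4$ in the fourth and fifth rows. Hence Lemma \ref{fan} applies in every row.

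(2) Suppose first that $q\not\equiv\pm1,\pm2,\pm3,\pm4,\pm9\pmod N$. If both $s+1$ and $s-1$ were congruent to elements of $\{\pm1,\pm2,\pm4\}$, then $s\equiv0$ or $\pm3$, since $N>10$. So we may choose a sign for which the vertex $s\pm1$ is not $1$, $2$ or $4$. The edge $[1,3]$ then occurs exactly once in $z_\pm=(q,1,3,s\pm1)$, and the units $2$ and $4$ are not on this cycle. Hence $z_\pm\ne0$.

The other residues are covered by the next table. Here $q\equiv\pm3$ forces $q\ge81$, and the last four rows are the reductions of $\dm3w_+=(3,6,27,7,1,9,2,27)$.
\[
\begin{array}{c|l|l|c|l}
\pm q&N&\text{cycle}&[c,d]&c\mp d\\ \hline
1&\ne13&\dm3z_+=(3,9,4)&[3,9]&6,\ 12\\
1&13&\dm3z_-=(3,9,2)&[3,9]&6,\ 12\\
2&\ne11&\dm3z_+=(6,3,9,5)=(6,9,5)&[5,6]&1,\ 11\\
2&11&\dm3z_-=(6,3,9,1)=(5,2,1)&[2,1]&1,\ 3\\
4&\ne19&\dm3z_+=(12,3,9,7)=(12,9,7)&[9,7]&2,\ 16\\
4&19&\dm3z_-=(12,3,9,1)=(7,9,1)&[7,9]&2,\ 16\\
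9&\ne11&z_-=(9,1,3,2)=(9,1,2)&[1,2]&1,\ 3\\
9&11&z_+=(9,1,3,4)=(2,1,4)&[2,1]&1,\ 3\\
3&\ne11,13,17,25,29&\dm3w_-=(3,6,27,5,7,9,4,27)&[5,7]&2,\ 12\\
3&11&\dm3w_+=(5,4,1,2)&[1,2]&1,\ 3\\
3&13&\dm3w_+=(3,6,1,4,2,1)&[6,1]&5,\ 7\\
3&17&\dm3w_+=(3,6,7,1,8,2,7)&[7,3]&4,\ 10\\
3&25,\ 29&\dm3w_+=(3,6,2,7,1,9,2)&[6,2]&4,\ 8
\end{array}
\]
In each row the edge occurs once, and each vertex in the last column is either an endpoint of the edge or a unit off the cycle. This is clear for $N>54$ and is checked directly for the smaller $N$. Lemma \ref{fan} completes the proof.
\end{proof}

\section{Restrictions on the Torsion Subgroups}\label{restrictions}

\begin{prop}\label{even}
Let $p=2$ and let $E$ be an elliptic curve over $F$. Then $E(F)$ has no point of order $14$, $18$ or $22$.
\end{prop}

\begin{proof}
Let $P$ have order $N=2M$ with $M=7,9$ or $11$. By Lemma \ref{reduction}, $(E,2P)$ is of Tate type. Write $E=\Gm/t^\Z$ locally. If the point $MP$ is not $-1\in\Gm$, then it is a square root of $t$, and $(E,P)$ is of Tate type. If $MP=-1$, we pass to $E/\dm{MP}=\Gm/t^{2\Z}$. The kernel of the dual isogeny is generated by the $F$-rational point $t$ of order $2$, which is not on the identity component. Adding it to the image of $2P$, we again get a pair of Tate type with a point of order $N$. By Proposition \ref{descent} and Mazur's theorem, it is enough to show that $\Theta_q\ne0$ for all $q$.

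For $N=14,18$, all forms are new and the eigenvalues of $U_2$ are roots of unity. For $q=8$ we have $z_+=(8,1,2,5)$, and Lemma \ref{fan} with the edge $[1,2]$ gives $z_+\notin2\M$. So Lemma \ref{climb} applies.

For $N=22$ we apply Lemma \ref{fan} to the following cycles from Lemma \ref{cycles}. The residues of $s$ and $u$ are determined by that of $q$, because they are even.
\[
\begin{array}{c|l|c|l}
\pm q\bmod22&\text{cycle}&[c,d]&c\mp d\\ \hline
8&(8,1,2,5)&[1,2]&1,\ 3\\
6&(6,1,2,7)&[1,2]&1,\ 3\\
10&(10,1,2,5)&[1,2]&1,\ 3\\
2&(2,5,4,7)&[5,4]&1,\ 9\\
4&(1,3,8,9,3,4,5,8)&[9,3]&6,\ 12
\end{array}
\]
The last two rows are $y$ and $w_+$ with $u\equiv6$, and they occur only for $q\ge64$. In the last row the unit $7$ is off the cycle.
\end{proof}

\begin{prop}\label{isogenies}
Let $E$ be an elliptic curve over $F$. Then $E(F)$ contains neither $\cy{24}$ nor $\cy2\oplus\cy{12}$. Moreover,
\begin{enumerate}
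\item if $p=2$, it contains neither $\cy{32}$ nor $\cy2\oplus\cy{16}$;
\item if $p=3$, it contains neither $\cy{63}$ nor $\cy{81}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $E(F)$ contains $\cy2\oplus\cy{2m}$, then a $2$-isogenous curve has a cyclic isogeny of degree $4m$ over $F$. The rational points of $X_0(24)$ and $X_0(32)$ are cusps, so the first statement and (1) follow from Proposition \ref{X0}.

Let $p=3$, and suppose that $P\in E(F)$ has order $63$. The curve $E/\dm{21P}$ has two different cyclic subgroups of order $21$ over $F$, namely the images of $\dm P$ and of $E[3]+\dm{9P}$. By Proposition \ref{X0}, both give rational points of $X_0(21)$. This is impossible, since the four non-cuspidal rational points have distinct $j$-invariants, none of which is $0$ or $1728$.

Suppose that $P$ has order $81$. Then $E$ and $E/\dm{27P}$ both give non-cuspidal points of $X_0(27)(F)=X_0(27)(\Q)$. There is only one such point, and it has complex multiplication by the order of discriminant $-27$. So $E$ has an endomorphism of degree $3$, but this order has no element of norm $3$.
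\end{proof}

\section{Main Result}\label{mainsection}

\begin{theorem}\label{main}
Let $F$ be the cyclotomic $\Z_p$-extension of $\Q$, and let $E$ be an elliptic curve defined over $F$.
\begin{enumerate}
\item If $p=2$, then $E(F)_{\tors}$ is isomorphic to one of the groups
\begin{align*}
&\cy N&&(1\le N\le12\text{ or }N=16),\\
&\cy2\oplus\cy{2N}&&(1\le N\le5).
\end{align*}
\item If $p=3$, then $E(F)_{\tors}$ is isomorphic to one of the groups
\begin{align*}
&\cy N&&(1\le N\le10\text{ or }N=12,21,27),\\
&\cy2\oplus\cy{2N}&&(1\le N\le5).
\end{align*}
\end{enumerate}
In both cases every listed group occurs.
\end{theorem}

\begin{proof}
Let $n$ be the order of a torsion point of $E(F)$.

Let $p=2$. By Proposition \ref{odd}, the odd part of $n$ is $1,3,5,7,9$ or $11$. By Propositions \ref{20}, \ref{even} and \ref{isogenies}, $n$ is not divisible by $14,18,20,22,24$ or $32$. Hence $n\le12$ or $n=16$.

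Let $p=3$. By Proposition \ref{odd}, the part of $n$ prime to $6$ is $1,5$ or $7$. By Propositions \ref{small}, \ref{20} and \ref{isogenies}, $n$ is not divisible by $14,15,16,18,20,24,63$ or $81$. Hence $n\le10$ or $n=12,21,27$.

In particular $E(F)_{\tors}$ is finite, so it is of the form $\cy N$ or $\cy2\oplus\cy{2N}$. In the second case, Proposition \ref{isogenies} and the above give $N\le5$.

It remains to realize the groups which are not supplied by Theorem \ref{cdkn}. Each of them is maximal in its list, so it is enough to find a non-cuspidal point over $F$ on the corresponding modular curve. We use the models given in \cite{KN}.

The curve $X_1(11)$ is $y^2-y=x^3-x^2$, and its cusps are defined over $\Q(\zeta_{11})$. The point
\[
\Bigl(\frac12,\ \frac{2+\sqrt2}4\Bigr)
\]
is defined over $F_8$ and is not a cusp.

The curve $X_1(2,10)$ is $y^2=x^3+x^2-x$, and its cusps are defined over $\Q(\zeta_5)$. It has the non-cuspidal points
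\[
\Bigl(\sqrt2,\ \sqrt{2+\sqrt2}\Bigr)\ \text{ over }F_{16},\qquad(\alpha,\alpha+1)\ \text{ over }F_9,
\]
where $\alpha=2\cos(\pi/9)$ satisfies $\alpha^3=3\alpha+1$.

The curve $X_1(16)$ is $y^2=x(x^2+1)(x^2+2x-1)$, and its cusps are defined over $\Q(\zeta_{16})$. Take $x=\cot(\pi/16)\in F_{16}$. Then $x-1/x=2\cot(\pi/8)=2+2\sqrt2$, so
\[
x^2+1=\frac1{\sin^2(\pi/16)},\qquad x^2+2x-1=(4+2\sqrt2)x=\frac x{\sin^2(\pi/8)}.
\]
Thus we obtain a point with
\[
y=\frac{\cot(\pi/16)}{\sin(\pi/16)\sin(\pi/8)}.
\]
Its field of definition is $F_{32}$, which is not contained in $\Q(\zeta_{16})$. Hence it is not a cusp.
\end{proof}

We return to the setting of \cite{LL,Fujita,Ejder}, now with a base field of infinite degree. The field $L$ below contains all $p$-power roots of unity and all quadratic fields.

\begin{corollary}
Let $E$ be an elliptic curve over $F$, and let $L$ be the maximal elementary abelian $2$-extension of $F$. The odd part of $E(L)_{\tors}$ is killed by $9\cdot5\cdot7\cdot11$ if $p=2$, and by $27\cdot5\cdot7$ if $p=3$. No smaller positive integer has this property for all $E$.
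\end{corollary}

\begin{proof}
The odd part is the direct sum of its eigenspaces under $\Gal(L/F)$. These are the odd parts of the groups $E^{(d)}(F)_{\tors}$ for the quadratic twists $E^{(d)}$ of $E$, as in \cite[Corollary 1.3]{LL}. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
We do not obtain a classification for $p\ge5$. There the $\Z_p$-extension is smaller than the real subfield of $\Q(\mu_{p^\infty})$, and the analogues of $\theta(a)$ are sums of paths whose length we cannot bound independently of $q$. Nor does our proof apply to all curves defined over $\Q(\mu_{2^\infty})$ or $\Q(\mu_{3^\infty})$, where the inequality of Lemma \ref{close} is no longer strict.
\end{remark}

\end{document}
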